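\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bB}{\mathbf{B}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\bI}{\mathbf{I}}\newcommand{\bJ}{\mathbf{J}}\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}\newcommand{\bU}{\mathbf{U}}
\newcommand{\bCoh}{\mathbf{Coh}}\newcommand{\bHiggs}{\mathbf{Higgs}}
\newcommand{\Hom}{\mathsf{Hom}}\newcommand{\Ext}{\mathsf{Ext}}\newcommand{\End}{\mathsf{End}}
\newcommand{\Exp}{\mathsf{Exp}}\newcommand{\Tr}{\mathsf{Tr}}\newcommand{\Fr}{\mathsf{Fr}}
\newcommand{\GSp}{\mathsf{GSp}}\newcommand{\CC}{\mathsf{CC}}\newcommand{\cc}{\mathsf{cc}}
\newcommand{\iso}{\mathsf{iso}}\newcommand{\sst}{\mathsf{ss}}\newcommand{\st}{\mathsf{st}}
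\newcommand{\tp}{\mathsf{top}}\newcommand{\pp}{\mathsf{p}}\newcommand{\qq}{\mathsf{q}}
\newcommand{\ual}{{\underline{\alpha}}}\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\uE}{\underline{E}}\newcommand{\uF}{\underline{F}}
\newcommand{\uG}{\underline{G}}\newcommand{\uS}{\underline{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Hall algebras of curves and Higgs bundles]{Hall algebras of curves, indecomposable bundles and Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the usual Hall algebra of a smooth projective curve of genus $g\geq 2$ with the cohomological Hall algebra of Higgs bundles. Over a finite field, the whole Hall algebra is an ordered product of the Hall algebra of torsion sheaves and of positive halves of quantum Borcherds algebras, one for each rational slope. We show that their root multiplicities count indecomposable bundles. Their simple root spaces are explicit spaces of automorphic functions, whose dimensions are Frobenius traces on the intersection cohomology of the moduli spaces of Higgs bundles. Over $\C$, we show that characteristic cycles identify the Hall algebra of constructible functions on sums of indecomposable bundles of a fixed slope with the Hall algebra of conic Lagrangian cycles on the stacks of semistable Higgs bundles.
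\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to relate the two Hall algebras attached to a smooth projective curve $X$ of genus $g\geq 2$: the usual Hall algebra $\bH_X$ of coherent sheaves, and the cohomological Hall algebra of Higgs sheaves constructed by Sala and Schiffmann in \cite{SS}.

For a quiver, the corresponding relation is known. By a theorem of Sevenhant and Van den Bergh \cite{SVdB}, the Hall algebra over $\F_q$ is the positive half of a quantum Borcherds algebra. Its root multiplicities count indecomposable representations, and its simple root vectors are the cuspidal functions. Bozec and Schiffmann \cite{BS} predicted that, as $q$ varies, these Borcherds algebras come from a single graded Lie algebra, their \emph{generic form}. Davison, Hennecart and Schlegel Mejia \cite{DHS1,DHS2} proved this prediction. The generic form is the BPS Lie algebra, which lies inside the cohomological Hall algebra of the preprojective algebra.

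Let us turn to curves. Write $M_\alpha$ for the moduli space of semistable Higgs bundles of rank and degree $\alpha=(r,d)$. It has dimension $2n_\alpha$, where $n_\alpha=(g-1)r^2+1$. For coprime $r,d$, the number of indecomposable bundles of class $\alpha$ over $\F_q$ is $q^{-n_\alpha}|M_\alpha(\F_q)|$, see \cite{S2,MS}. The program of \cite{SS} is to find the representation theory behind this identity. The expectation stated there is that one Lie algebra should be a generic form of the Hall algebras of all curves of genus $g$, and should also govern the cohomological Hall algebra.

The cohomological side is now well developed. For each slope $\nu$, the semistable cohomological Hall algebra is built from a BPS Lie algebra $\gfrak_\nu$, freely generated by the intersection cohomology of the spaces $M_\alpha$ \cite{DHS1}; see \cite{DHKSV} for all slopes together. The link with $\bH_X$ has remained heuristic \cite{S3}. The argument used for quivers does not apply, because the graded pieces of $\bH_X$ have infinite dimension. Moreover, the relations between cusp forms involve their Rankin--Selberg $L$-functions \cite{KSV}, and are not of Borcherds type.

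We get around this by relaxing cuspidality. Let $f$ be a finitely supported function on the vector bundles of class $\alpha$ over $\F_q$, that is, an unramified automorphic function for $\mathsf{GL}_r$. For nonzero bundles $F,G$, consider the constant term
\[
\sum_{\xi\in\Ext^1(G,F)} f(E_\xi)\ ,
\]
where $E_\xi$ is the middle term of $\xi$. We call $f$ \emph{semicuspidal} if this sum vanishes whenever the slopes satisfy $\mu(F)>\mu(G)$, and \emph{strictly semicuspidal} if it vanishes whenever $\mu(F)\geq\mu(G)$. Denote these spaces by $\bB[\alpha]\supseteq\bP[\alpha]$. Let $\bB_\nu$ be the span of the unit and of the $\bB[\alpha]$ of slope $\nu$, and let $\bB_\infty$ be the Hall algebra of torsion sheaves. Following \cite{FSS}, a bundle is \emph{isoslopy} if all its indecomposable summands have the same slope.

\begin{theorem}[Theorems \ref{T:restriction} and \ref{T:free}, Proposition \ref{P:factor}]\label{T:A}
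Let $X$ be defined over $\F_q$.
\begin{enumerate}
\item[(a)] Every function on the isoslopy bundles of class $\alpha$ extends uniquely to a semicuspidal function.
\item[(b)] Each $\bB_\nu$ is a subalgebra of $\bH_X$, and multiplication in order of decreasing slope gives an isomorphism of vector spaces $\bigotimes_{\nu\in\Q\cup\{\infty\}}\bB_\nu\simeq\bH_X$.
\item[(c)] For $\nu\in\Q$, the algebra $\bB_\nu$ is freely generated by its strictly semicuspidal functions. It is the positive half of a quantum Borcherds algebra, whose root multiplicities are the numbers of indecomposable bundles of slope $\nu$.
\end{enumerate}
\end{theorem}

For coprime $r,d$, part (a) exhibits a natural space of automorphic functions of dimension $q^{-n_\alpha}|M_\alpha(\F_q)|$, with a canonical basis indexed by the indecomposable bundles.

Our second result counts the generators. For a very general complex curve of genus $g$, put
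\begin{equation}\label{E:V}
\VV^i_\alpha=IH_c^{\,i+2n_\alpha}(M_\alpha,\Q)(n_\alpha)\ .
\end{equation}
These Hodge structures are representations of $\GSp_{2g}$, and $\gfrak_\nu$ is the free Lie algebra on their duals. A curve $X$ over $\F_q$ determines a Frobenius conjugacy class $\Fr_X$ in the same group.

\begin{theorem}[Theorem \ref{T:count}]\label{T:B}
For every curve $X$ of genus $g$ over any finite field, and every class $\alpha$ of slope $\nu\in\Q$, we have
\[
\dim\bP[\alpha]=\Tr\big(\Fr_X,\VV_\alpha\big)\ ,\qquad
\dim\bB[\alpha]=\Tr\big(\Fr_X,\mathsf U(\gfrak_\nu)[\alpha]^\vee\big)\ ,
\]
where the traces are alternating sums over the cohomological degree.
\end{theorem}

Thus $\gfrak_\nu$ is the generic form of $\bB_\nu$, in the same sense as for quivers. Theorems \ref{T:A} and \ref{T:B} are the counterparts for curves of the Sevenhant--Van den Bergh theorem and of the Bozec--Schiffmann positivity conjecture.

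Over $\C$ both Hall algebras live on the same curve, and we obtain an isomorphism. Here $\bH_X$ consists of constructible functions. Those supported on isoslopy bundles of slope $\nu$ form a subalgebra $\bH^{\iso}_\nu$, which contains the Hall Lie algebra of functions on indecomposable bundles of that slope (cf.\ \cite{Ri,Jo}). On the other side, the product of \cite{SS} is defined on conic Lagrangian cycles, before passing to homology. Let $\bL^{\sst}_\nu$ be the resulting algebra of cycles on the stacks of semistable Higgs bundles of slope $\nu$.

\begin{theorem}[Theorem \ref{T:cc}]\label{T:C}
Let $X$ be defined over $\C$. The characteristic cycle, restricted to the semistable locus, is an isomorphism of rings $\bH^{\iso}_\nu\simeq\bL^{\sst}_\nu$. In particular, for coprime $r,d$, it identifies the constructible functions on the indecomposable bundles of class $\alpha$ with the conic Lagrangian cycles on $M_\alpha$.
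\end{theorem}

Constructible functions on a smooth variety correspond to conic Lagrangian cycles on its cotangent bundle. Indecomposable bundles only form a constructible set, but Theorem \ref{T:C} says that $M_\alpha$ behaves as its cotangent bundle. This is a geometric counterpart of the identity recalled above. We also prove that $\bL^{\sst}_\nu$ is free on the stable locus (Theorem \ref{T:freeL}), in parallel with Theorem \ref{T:A} (c).

Both comparisons rest on one splitting theorem (Theorem \ref{T:split}): the functions on isoslopy bundles form a complement to the span of the Hall products whose subobject is destabilizing. Over $\F_q$, this span is the orthogonal of the semicuspidal functions. Over $\C$, we show that it consists exactly of the functions whose characteristic cycle is unstable.

Several ideas come from earlier work. Triangularity with respect to the dimension of endomorphism algebras underlies the PBW theorems of \cite{GP,BG}. Semicuspidality and factorizations by slope are familiar for KLR algebras \cite{TW} and shuffle algebras \cite{Ne}; see \cite{Yuan} for the spherical part of $\bH_X$. Theorem \ref{T:A} (b) follows the usual pattern of such factorizations. Functions whose constant terms vanish on a cone arise from Arthur's truncation \cite{Ar}, and truncated traces were related to indecomposable bundles by Chaudouard and Yu \cite{Ch,Yu}. The compatibility of characteristic cycles with Hall products is due to Hennecart \cite{He}, see also \cite{Yuan}. Our use of Harder--Narasimhan filtrations on Lagrangians is modelled on \cite{BKT}, and a related decomposition for $D$-modules is conjectured in \cite{BPT}.

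Let us end by pointing out what is not done here. Our comparisons hold slope by slope, and we do not compare the commutation relations between different slopes. Theorem \ref{T:B} matches the generators of two free algebras by counting them, as for quivers. Theorem \ref{T:C} gives a canonical map, but only reaches the middle degree of the cohomological Hall algebra.

The paper is arranged as follows. Section \ref{S:hall} fixes notation, and Section \ref{S:split} proves the splitting theorem. Sections \ref{S:semi} and \ref{S:count} deal with finite fields, and Sections \ref{S:cc} and \ref{S:freeL} with complex curves.

\section{Hall algebras of coherent sheaves on a curve}\label{S:hall}

In this section we set up Hall algebras over $\F_q$ and over $\C$ in a common notation.

\subsection{The curve}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g\geq2$ over $k=\F_q$ or $k=\C$. The \emph{class} of a coherent sheaf is the pair formed by its rank and degree. It lies in
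\[
(\Z^2)^+=\{(r,d)\in\Z^2\mid r>0,\text{ or } r=0\text{ and }d\geq0\}\ .
\]
A nonzero class has slope $\mu(r,d)=d/r\in\Q\cup\{\infty\}$. For $\alpha=(r,d)$ and $\beta=(r',d')$, the Euler form and its symmetrization are
\[
\langle\alpha,\beta\rangle=(1-g)rr'+rd'-r'd\ ,\qquad(\alpha,\beta)=2(1-g)rr'\ .
\]
We order the nonzero classes totally: $\beta\prec\beta'$ if $\mu(\beta)<\mu(\beta')$, or if $\beta'=t\beta$ with $t>1$. The classes $\beta\succeq\alpha$ of bounded rank form a well-ordered set.

The stack $\bCoh_\alpha$ of coherent sheaves of class $\alpha$ is smooth of dimension $D_\alpha=-\langle\alpha,\alpha\rangle$. For a tuple $\ual=(\alpha_1,\dots,\alpha_s)$ we put $\bCoh_\ual=\prod_i\bCoh_{\alpha_i}$ and $D_\ual=\sum_iD_{\alpha_i}$.

\subsection{Hall algebras}
If $k=\F_q$, let $\bH[\ual]$ be the space of finitely supported real functions on the isomorphism classes in $\bCoh_\ual(k)$. Put $v=\sqrt q$, and let $\int$ denote summation. If $k=\C$, let $\bH[\ual]$ be the group of $\Z$-valued constructible functions on $\bCoh_\ual$ supported on a substack of finite type. Put $v=-1$, and let $\int$ denote integration with respect to the Euler characteristic.

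In both cases, define $m\colon\bH[\beta,\gamma]\to\bH[\beta+\gamma]$ by
\[
m(f)(E)=v^{\langle\gamma,\beta\rangle}\int_{F\subseteq E}f(F,E/F)\ ,
\]
where $F$ runs over the subsheaves of class $\beta$. Write $m_i$ for $m$ applied to the variables $i$ and $i+1$. Then $m\,m_1=m\,m_2$, see \cite{S1,Jo}, and we again denote iterated products by $m$. In particular $\bH_X=\bigoplus_\alpha\bH[\alpha]$ is an associative algebra. Subobjects are written on the left throughout, so our products are opposite to those of \cite{SS}.

\subsection{Destabilizing products}
For a class $\alpha$ of positive rank, put
\[
\bI[\alpha]=\sum_{\beta+\gamma=\alpha,\ \mu(\beta)>\mu(\alpha)}m\big(\bH[\beta,\gamma]\big)\ \subseteq\ \bH[\alpha]\ .
\]
The vector bundles of class $\alpha$ whose consecutive Harder--Narasimhan (HN) slopes differ by at most $2g-2$ form a bounded family. Fix an open substack $U_\alpha\subset\bCoh_\alpha$ of finite type containing them.

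\begin{lemma}\label{L:far}
A function in $\bH[\alpha]$ which vanishes on $U_\alpha$ belongs to $\bI[\alpha]$. The sheaf underlying a semistable Higgs sheaf of class $\alpha$ belongs to $U_\alpha$.
\end{lemma}
\begin{proof}
A sheaf $E$ outside $U_\alpha$ has torsion, or two consecutive HN slopes differing by more than $2g-2$. So a proper nonzero step $F$ of its HN filtration, whose position depends only on the HN type, satisfies
\[
\Ext^1(E/F,F)^*=\Hom(F,E/F\otimes\omega_X)=0\ .
\]
This $F$ has slope $>\mu(\alpha)$ and is preserved by every Higgs field, which gives the second claim.

For the first, we may assume that $f$ is supported on one such HN stratum. Put $f'(F,G)=f(F\oplus G)$ if $F$ and $G$ have the HN types of the chosen step and of its quotient, and $f'(F,G)=0$ otherwise. The HN filtration is unique and splits at $F$, so $m(f')$ equals $f$ up to a power of $v$.
\end{proof}

\section{Splitting theorem}\label{S:split}

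In this section $k$ is $\F_q$ or $\C$, and $\alpha$ is a class of slope $\nu\in\Q$. Let $\bH^{\iso}[\alpha]\subseteq\bH[\alpha]$ consist of the functions supported on isoslopy bundles.

\begin{theorem}\label{T:split}
We have $\bH[\alpha]=\bH^{\iso}[\alpha]\oplus\bI[\alpha]$.
\end{theorem}

\subsection{Sorted pairs}
Put $e(E)=\dim\End(E)$. We recall two classical facts.

\begin{lemma}\label{L:end}
\begin{enumerate}
\item[(a)] If $0\to F\to E\to G\to0$ does not split, then $e(E\oplus R)<e(F\oplus G\oplus R)$ for every sheaf $R$.
\item[(b)] Suppose that $F$ and $G$ have no common indecomposable summand. The subsheaves of $F\oplus G$ isomorphic to $F$, with quotient isomorphic to $G$, are the graphs of the morphisms $F\to G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Adding $R$ to $F$ and $E$, we may assume $R=0$. We have $e(E)\leq\dim\Hom(F\oplus G,E)$ and $\dim\Hom(F,E)\leq\dim\Hom(F,F\oplus G)$. Since $\mathsf{id}_G$ does not lift to $E$, we also have $\dim\Hom(G,E)<\dim\Hom(G,F\oplus G)$.

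(b) By (a), an embedding $(i_1,i_2)\colon F\to F\oplus G$ with quotient $G$ has a retraction, so $j_1i_1+j_2i_2=\mathsf{id}_F$ for some $j_1,j_2$. The map $j_2i_2$ factors through $G$, so it lies in the radical of $\End(F)$. Hence $i_1$ is invertible.
\end{proof}

By the Krull--Schmidt theorem, every sheaf decomposes as $E\simeq E^+\oplus E^-$, where $E^+$ collects the indecomposable summands of slope $>\nu$, including the torsion ones. A sheaf $E$ of class $\alpha$ is isoslopy if and only if $E^+=0$. We call $E$ \emph{positive} if $E^-=0$. We call a pair $(F,G)$ \emph{sorted} if $F^-=0$ and $G^+=0$. The direct sum is a bijection from sorted pairs to sheaves, up to isomorphism.

For $f\in\bH_X$, define a function of two variables by
\[
\sigma(f)(F,G)=\begin{cases}v^{-\langle G,F\rangle-2\dim\Hom(F,G)}\,f(F\oplus G)&\text{if $(F,G)$ is sorted,}\\0&\text{otherwise.}\end{cases}
\]
When $k=\C$, this function is again constructible with support of finite type. Indeed, the direct summands of the members of a bounded family form a bounded family. Within a bounded family, the sheaves having a nonzero summand of slope $>\nu$, or of slope $\leq\nu$, form a constructible set, by Chevalley's theorem applied to the direct sum maps. We write $\sigma_i$ for $\sigma$ applied to the $i$-th variable.

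The \emph{level} of a nonzero function $f$ of $s$ variables is the maximum of $e(E_1\oplus\dots\oplus E_s)$ on its support. The zero function has level $-\infty$.

\begin{lemma}\label{L:level}
The operators $m_i$ and $\sigma_i$ do not raise the level. The operator $\mathsf{id}-m_i\sigma_i$ strictly lowers the level of every nonzero function.
\end{lemma}
\begin{proof}
The first claim is clear for $\sigma_i$, and follows from Lemma \ref{L:end} (a) for $m_i$. Let $f$ have level $n$, and evaluate $m_i\sigma_if$ at a tuple with $e(\bigoplus_j E_j)\geq n$. By Lemma \ref{L:end} (a), only split subsheaves $F\subseteq E_i$ contribute. As $(F,E_i/F)$ must be sorted, we get $F\simeq E_i^+$ and $E_i/F\simeq E_i^-$. By Lemma \ref{L:end} (b), these subsheaves form the affine space $\Hom(E_i^+,E_i^-)$, whose volume is $v^{2\dim\Hom(E_i^+,E_i^-)}$. So $m_i\sigma_if$ and $f$ agree at this tuple.
\end{proof}

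\subsection{Proof of Theorem \ref{T:split}}
Let $\bU\subseteq\bH[\alpha]$ consist of the functions vanishing on isoslopy bundles, so that $\bH[\alpha]=\bH^{\iso}[\alpha]\oplus\bU$. Then $\sigma(\bU)$ consists of all functions supported on the sorted pairs $(F,G)$ of total class $\alpha$ with $F\neq0$. Hence $\bJ=m\sigma(\bU)$ is contained in $\bI[\alpha]$.

Consider the endomorphism of $\bH[\alpha]$ equal to the identity on $\bH^{\iso}[\alpha]$ and to $m\sigma$ on $\bU$. It differs from the identity by an operator which lowers the level, so it is bijective. Therefore
\[
\bH[\alpha]=\bH^{\iso}[\alpha]\oplus\bJ\ .
\]

It remains to prove that $\bI[\alpha]\subseteq\bJ$. Put $\bK=\bigoplus_{\mu(\beta)>\nu}\bH[\beta,\alpha-\beta]$. We show that $m(f)\in\bJ$ for $f\in\bK$, by induction on the level $n$ of $f$. The idea is to move $F^-$ to the right of the product, and then $G^+$ to the left. Put
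\[
f'=m_2\sigma_1f\ ,\qquad f''=m_1\sigma_2f'\ .
\]
Both functions have level at most $n$.

If $f(F,G)\neq0$, then $\mu(F)>\nu$, so $F^+\neq0$. Thus $f'$ is supported on pairs whose first entry is nonzero and positive. In turn, $f''$ is supported on pairs $(F,G)$ where $G^+=0$ and $F$ is an extension of a positive sheaf by a nonzero positive sheaf. In particular $f',f''\in\bK$. By associativity,
\[
m(f)-m(f')=m(f-m_1\sigma_1f)\ ,\qquad m(f')-m(f'')=m(f'-m_2\sigma_2f')\ .
\]
The arguments of $m$ on the right belong to $\bK$ and have level $<n$. By induction, $m(f)\equiv m(f'')$ modulo $\bJ$.

Finally, suppose that $f''(F,G)\neq0$ and $e(F\oplus G)=n$. As $\sigma_2f'$ has level at most $n$, the extension producing $F$ splits, by Lemma \ref{L:end} (a). So $F$ is nonzero and positive, and $(F,G)$ is sorted. Hence $f''$ is the sum of an element of $\sigma(\bU)$ and an element of $\bK$ of level $<n$. By induction again, $m(f'')\in\bJ$. \qed

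\section{Semicuspidal functions}\label{S:semi}

Throughout this section $k=\F_q$.

\subsection{Constant terms}
Green's scalar product $(f\,|\,h)=\sum_Ef(E)h(E)/|\mathsf{Aut}\,E|$ is positive definite. The adjoint of $m$ is the map $\Delta_{\beta,\gamma}\colon\bH[\beta+\gamma]\to\bH[\beta]\otimes\bH[\gamma]$ given by
\[
\Delta_{\beta,\gamma}(f)(F,G)=\frac{v^{-\langle\gamma,\beta\rangle}}{|\Ext^1(G,F)|}\sum_{\xi\in\Ext^1(G,F)}f(E_\xi)\ .
\]
These maps are coassociative. Green's theorem \cite{Gr,S1} states that, for homogeneous $f,h$,
\begin{equation}\label{E:green}
\Delta_{\beta,\gamma}(fh)=\sum_{\beta_1+\beta_2=\beta,\ \gamma_1+\gamma_2=\gamma}v^{(\gamma_1,\beta_2)}\,\Delta_{\beta_1,\gamma_1}(f)\,\Delta_{\beta_2,\gamma_2}(h)\ ,
\end{equation}
where tensors are multiplied componentwise. The sum is finite.

For $f\in\bH[\alpha]$, let $S(f)$ be the set of nonzero classes $\beta$ such that $\Delta_{\beta,\alpha-\beta}(f)\neq0$. If $f$ and $\alpha$ are nonzero, it contains $\alpha$.

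\begin{definition}
A function $f\in\bH[\alpha]$ is \emph{semicuspidal} if $\mu(\beta)\leq\mu(\alpha)$ for all $\beta\in S(f)$. It is \emph{strictly semicuspidal} if $\mu(\beta)<\mu(\alpha)$ for all $\beta\in S(f)\setminus\{\alpha\}$. We denote these spaces by $\bB[\alpha]$ and $\bP[\alpha]$, and put
\[
\bB_\nu=\R\oplus\bigoplus_{\mu(\alpha)=\nu}\bB[\alpha]\ ,\qquad\bP_\nu=\bigoplus_{\mu(\alpha)=\nu}\bP[\alpha]\ .
\]
\end{definition}

By \eqref{E:green}, $\bB_\nu$ is a subalgebra of $\bH_X$. For $\nu=\infty$ it is the Hall algebra of torsion sheaves.

\begin{remark}
In positive rank this agrees with the definition in the introduction. The conditions with $F$ torsion say that $f$ is supported on vector bundles. The conditions where $F$ has torsion are then automatic. If $G$ has torsion part $T$, then $1_F1_G$ is proportional to $(1_F1_T)1_{G/T}$, so the conditions where $G$ has torsion follow from the others.
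\end{remark}

\begin{theorem}\label{T:restriction}
Let $\alpha$ have positive rank. Restriction is an isomorphism from $\bB[\alpha]$ onto the space of functions on the finite set of isoslopy bundles of class $\alpha$.
\end{theorem}
\begin{proof}
By adjunction, $\bB[\alpha]=\bI[\alpha]^\perp$. By Lemma \ref{L:far}, $\bI[\alpha]$ contains $1_E$ for all but finitely many $E$. So $\bI[\alpha]$ has finite codimension, and every linear form vanishing on it is the scalar product with a finitely supported function. Hence the scalar product identifies $\bB[\alpha]$ with $(\bH[\alpha]/\bI[\alpha])^*$. By Theorem \ref{T:split}, this space is $\bH^{\iso}[\alpha]^*$. The resulting isomorphism is restriction, up to the weights $1/|\mathsf{Aut}\,E|$.
\end{proof}

\subsection{Factorization by slope}
Let $f\in\bH[\alpha]$, with $f$ and $\alpha$ nonzero. Every element of $S(f)$ is the class of a subsheaf of a sheaf in the support of $f$. Only finitely many such classes are $\succeq\alpha$, so $S(f)$ has a largest element $\tp(f)\succeq\alpha$. Let $\bH^{<\nu}[\gamma]$ be the space of those $h\in\bH[\gamma]$ for which all elements of $S(h)$ have slope $<\nu$. In particular $\bH^{<\nu}[0]=\R$.

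\begin{lemma}\label{L:top}
Let $\beta$ be a nonzero class of slope $\nu$, and let $\gamma\in(\Z^2)^+$.
\begin{enumerate}
\item[(a)] If $0\neq t\in\bB[\beta]\otimes\bH^{<\nu}[\gamma]$, then $\Delta_{\beta,\gamma}m(t)=t$ and $\tp(m(t))=\beta$.
\item[(b)] If $f\in\bH[\beta+\gamma]$ and $\tp(f)=\beta$, then $\Delta_{\beta,\gamma}(f)\in\bB[\beta]\otimes\bH^{<\nu}[\gamma]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $f\in\bB[\beta]$ and $h\in\bH^{<\nu}[\gamma]$. Consider a nonzero term of Green's formula for any component of the coproduct of $fh$, with $\beta_1+\beta_2\neq0$. If $\beta_2\neq0$, then $\mu(\beta_1+\beta_2)<\nu$. If $\beta_2=0$, then $\beta_1\preceq\beta$, and the term with $\beta_1=\beta$ is $f\otimes h$.

(b) We use coassociativity. If $(\Delta_{\beta_1,\beta-\beta_1}\otimes1)\Delta_{\beta,\gamma}(f)\neq0$ with $\beta_1\neq0$, then $\beta_1\in S(f)$, so $\mu(\beta_1)\leq\nu$. If $(1\otimes\Delta_{\beta_2,\gamma-\beta_2})\Delta_{\beta,\gamma}(f)\neq0$ with $\beta_2\neq0$, then $\beta+\beta_2\in S(f)$. So $\beta+\beta_2\prec\beta$, which forces $\mu(\beta_2)<\nu$.
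\end{proof}

\begin{proposition}\label{P:factor}
For every nonzero class $\alpha$, multiplication is an isomorphism
\[
\bigoplus_{\substack{\alpha_1+\dots+\alpha_s=\alpha\\ \mu(\alpha_1)>\dots>\mu(\alpha_s)}}\bB[\alpha_1]\otimes\dots\otimes\bB[\alpha_s]\ \stackrel{\sim}{\longrightarrow}\ \bH[\alpha]\ .
\]
\end{proposition}
\begin{proof}
If $\tp(f)=\beta$, then by Lemma \ref{L:top} the function $f-m\Delta_{\beta,\alpha-\beta}(f)$ is zero or has a smaller top. This process stops, since the tops lie in a well-ordered set. With Lemma \ref{L:top} (a), we obtain that multiplication is an isomorphism
\[
\bigoplus_\beta\bB[\beta]\otimes\bH^{<\mu(\beta)}[\alpha-\beta]\simeq\bH[\alpha]\ ,
\]
and that the top of a function is the largest $\beta$ for which it has a nonzero component. Thus $\bH^{<\nu}[\alpha]$ corresponds to the terms with $\mu(\beta)<\nu$. Now iterate on the second factor. After the first step all slopes are finite, so the rank drops each time.
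\end{proof}

\subsection{Freeness}
\begin{theorem}\label{T:free}
For $\nu\in\Q$, multiplication is an isomorphism from the tensor algebra $\mathsf T(\bP_\nu)$ onto $\bB_\nu$. The component of class $\alpha$ of the free Lie algebra on $\bP_\nu$ has dimension equal to the number of indecomposable bundles of class $\alpha$.
\end{theorem}
\begin{proof}
Let $\Delta_\nu$ be the sum of the maps $\Delta_{\beta,\gamma}$ for which each of $\beta,\gamma$ is zero or of slope $\nu$. Coassociativity shows, as in Lemma \ref{L:top} (b), that $\Delta_\nu(\bB_\nu)\subseteq\bB_\nu\otimes\bB_\nu$. Two classes of slope at most $\nu$ can only add up to a class of slope $\nu$ if both have slope $\nu$. So \eqref{E:green} holds for $\Delta_\nu$ on $\bB_\nu$. The primitive elements of $\Delta_\nu$ are exactly $\bP_\nu$.

The graded pieces of $\bB_\nu$ are finite dimensional, and $\Delta_\nu$ is adjoint to the product for a positive definite form. Hence $\bP[\alpha]$ is the orthogonal complement in $\bB[\alpha]$ of the products of elements of $\bB_\nu$ of smaller rank. Therefore $\bP_\nu$ generates $\bB_\nu$.

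For $f\in\bP[\beta]$ and $h\in\bP[\gamma]$, put $T(f\otimes h)=v^{(\beta,\gamma)}h\otimes f$. The induced operators $T_1,\dots,T_{n-1}$ on $\bP_\nu^{\otimes n}$ are self-adjoint and satisfy the braid relations. Their norm is at most $q^{1-g}<1$. By \eqref{E:green}, products of different numbers of primitive elements are orthogonal, and
\[
(m(t)\,|\,m(t'))=\Big(t\ \Big|\ \sum_{w\in\mathfrak S_n}T_w\,t'\Big)\qquad\text{for }t,t'\in\bP_\nu^{\otimes n}\ .
\]
By a theorem of Bo\.zejko and Speicher \cite[\S2]{BoSp}, the operator $\sum_wT_w$ is strictly positive whenever the $T_i$ are self-adjoint, have norm $<1$ and satisfy the braid relations. So $\mathsf T(\bP_\nu)\to\bB_\nu$ is injective.

Let $I_\alpha$ be the number of indecomposable bundles of class $\alpha$. Theorem \ref{T:restriction} and the Krull--Schmidt theorem give
\begin{equation}\label{E:hilb}
\prod_{\mu(\alpha)=\nu}(1-z^\alpha)^{-I_\alpha}=1+\sum_{\mu(\alpha)=\nu}\dim\bB[\alpha]\,z^\alpha=\Big(1-\sum_{\mu(\alpha)=\nu}\dim\bP[\alpha]\,z^\alpha\Big)^{-1}\ .
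\end{equation}
The last claim now follows from the PBW theorem for the free Lie algebra.
\end{proof}

Choose a homogeneous basis of $\bP_\nu$, with classes $\alpha_i$. All entries of the Borcherds--Cartan matrix $(\alpha_i,\alpha_j)$ are negative, so there are no Serre relations. Theorem \ref{T:free} thus identifies $(\bB_\nu,\Delta_\nu)$ with the positive half of the corresponding quantum Borcherds algebra. This completes the proof of Theorem \ref{T:A}.

\section{The generic form}\label{S:count}

We now compare \eqref{E:hilb} with the cohomological Hall algebra. Fix $\nu\in\Q$. All sums over $\alpha$ in this section run over the classes of slope $\nu$.

\subsection{Kac polynomials}
Let $R_g$ be the representation ring of $\GSp_{2g}$, tensored with $\Q$. It is a $\lambda$-ring, and we write $\Exp$ for the plethystic exponential. By \cite{S2} there are elements $A_\alpha\in R_g$ such that $A_\alpha(\Fr_X)$ is the number of absolutely indecomposable bundles of class $\alpha$, for every curve $X$ of genus $g$ over a finite field.

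Indecomposable bundles over $\F_q$ correspond to Frobenius orbits of indecomposable bundles over $\overline{\F}_q$. An orbit of $n$ bundles of class $\alpha$ gives a bundle of class $n\alpha$. Hence
\begin{equation}\label{E:galois}
\prod_\alpha(1-z^\alpha)^{-I_\alpha}=\exp\Big(\sum_{n\geq1}\sum_\alpha\frac{A_\alpha(\Fr_X^n)}{n}z^{n\alpha}\Big)=\Exp\Big(\sum_\alpha A_\alpha z^\alpha\Big)(\Fr_X)\ .
\end{equation}

\subsection{The BPS Lie algebra}
Let $Y$ be a complex curve of genus $g$ such that $H^1(Y,\Q)$ has Mumford--Tate group $\GSp_{2g}$, for instance a very general curve. Representations of $\GSp_{2g}$ then form a full subcategory of rational Hodge structures, closed under subobjects. So $R_g$ embeds as a $\lambda$-ring in the rational Grothendieck ring of mixed Hodge structures. We complete the latter as the weights tend to $-\infty$, and put $\LL=[\Q(-1)]$. The class of a graded object is the alternating sum of the classes of its components.

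We use two known results on the stacks $\bHiggs^{\sst}_\alpha$ of semistable Higgs bundles on $Y$. First, \cite[Theorem 1.3.3]{FSS} computes their motivic classes by the motivic form of the explicit formula for $A_\alpha$ in \cite{S2}. The Hodge realization of this result is
\begin{equation}\label{E:FSS}
1+\sum_\alpha\LL^{\langle\alpha,\alpha\rangle}\big[H^*_c(\bHiggs^{\sst}_\alpha)\big]z^\alpha=\Exp\Big(\frac{\LL}{\LL-1}\sum_\alpha A_\alpha z^\alpha\Big)\ .
\end{equation}

Second, define $\VV_\alpha$ by \eqref{E:V}. By \cite{DHS1}, the BPS Lie algebra $\gfrak_\nu$ is the free graded Lie algebra on $\bigoplus_\alpha\VV_\alpha^\vee$, and there is a PBW isomorphism of graded mixed Hodge structures
\begin{equation}\label{E:DHS}
\Q\oplus\bigoplus_\alpha\Big(H^*_c(\bHiggs^{\sst}_\alpha)[2D_\alpha](D_\alpha)\Big)^\vee\simeq\mathsf{Sym}\big(\gfrak_\nu\otimes H^*(B\C^*)\big)\ .
\end{equation}
The left-hand side is the semistable cohomological Hall algebra of \cite{SS}.

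\begin{theorem}\label{T:count}
Each $\VV^i_\alpha$ is a representation of $\GSp_{2g}$. For every curve $X$ of genus $g$ over a finite field,
\[
\dim\bP[\alpha]=\sum_i(-1)^i\,\Tr(\Fr_X,\VV^i_\alpha)\ ,\qquad\dim\bB[\alpha]=\Tr\big(\Fr_X,\mathsf U(\gfrak_\nu)[\alpha]^\vee\big)\ .
\]
\end{theorem}
\begin{proof}
The dual of $H^*(B\C^*)$ has class $\LL/(\LL-1)$. Comparing \eqref{E:FSS} with the dual of \eqref{E:DHS} gives $[\gfrak_\nu[\alpha]^\vee]=A_\alpha$. As $\gfrak_\nu$ is free, we get
\begin{equation}\label{E:generic}
\Exp\Big(\sum_\alpha A_\alpha z^\alpha\Big)=1+\sum_\alpha\big[\mathsf U(\gfrak_\nu)[\alpha]^\vee\big]z^\alpha=\Big(1-\sum_\alpha[\VV_\alpha]z^\alpha\Big)^{-1}\ .
\end{equation}
In particular $[\VV_\alpha]\in R_g$.

The Hitchin map is proper, and equivariant for a $\C^*$-action contracting its base. So the intersection cohomology of $M_\alpha$ is pure, and $\VV^i_\alpha$ is a polarizable Hodge structure of weight $i$. Consequently no simple summand cancels in $[\VV_\alpha]$, and each of them is a representation of $\GSp_{2g}$.

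Now evaluate \eqref{E:generic} at $\Fr_X$, and compare with \eqref{E:hilb} and \eqref{E:galois}.
\end{proof}

\begin{example}
Put $h_n=|\mathsf{Pic}^0(X)(\F_{q^n})|$. Then $\dim\bP[(1,0)]=h_1$, and
\[
\dim\bP[(2,1)]=A_{(2,1)}(\Fr_X)\ ,\qquad\dim\bP[(2,0)]=A_{(2,0)}(\Fr_X)-\tfrac12(h_1^2-h_2)\ .
\]
\end{example}

\section{Characteristic cycles}\label{S:cc}

From now on $k=\C$.

\subsection{Lagrangian cycles}
A Higgs sheaf is a pair $\uE=(E,\theta\colon E\to E\otimes\omega_X)$. Higgs sheaves form an abelian category of homological dimension two, with Euler form $(\ ,\ )$, and $\Ext^2(\uG,\uF)=\Hom(\uF,\uG)^*$. The stack $\bHiggs_\ual=\prod_i\bHiggs_{\alpha_i}$ is the cotangent stack $T^*\bCoh_\ual$, see \cite[\S2]{SS}.

Every open substack $U\subset\bCoh_\ual$ of finite type has the form $[Q/G]$, with $Q$ a smooth variety and $G$ a connected group. Then $T^*U=[T^*_GQ/G]$, where $T^*_GQ\subset T^*Q$ is the zero fibre of the moment map. All the constructions below are made in these charts, and dimensions are those of stacks.

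A constructible subset of $\bHiggs_\ual$ is \emph{conic} if it is stable under simultaneous scaling of the Higgs fields. A conic subset is \emph{isotropic} if the Liouville form $\lambda$ vanishes on the smooth locus of its closure. It then has dimension at most $D_\ual$, and $\lambda$ pulls back to zero on every smooth variety mapping to it \cite[\S8.3]{KS}. By a \emph{Lagrangian} we mean an irreducible, closed, conic, isotropic substack of dimension $D_\ual$.

For a conic open substack $\mathcal U$ of finite type, let $\bL(\mathcal U)$ be the free abelian group on the Lagrangians meeting $\mathcal U$. The characteristic cycle $\CC$ is an isomorphism from the constructible functions on $U$ onto $\bL(T^*U)$. We normalize it by sending the Euler obstruction of an irreducible closed substack $Z$ to $(-1)^{\dim Z}$ times its conormal variety.

\subsection{The Hall algebra of Lagrangian cycles}
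Let $\alpha=\sum_i\alpha_i$. The stacks of filtered objects with successive quotients of classes $\alpha_1,\dots,\alpha_s$ give convolution diagrams
\[
\bCoh_\ual\xleftarrow{\ b\ }\widetilde{\bCoh}_\ual\xrightarrow{\ a\ }\bCoh_\alpha\ ,\qquad
\bHiggs_\ual\xleftarrow{\ \qq\ }\widetilde{\bHiggs}_\ual\xrightarrow{\ \pp\ }\bHiggs_\alpha\ .
\]
The maps $a$ and $\pp$ are proper and representable. The map $b$ is smooth of relative dimension $-\sum_{i<j}\langle\alpha_j,\alpha_i\rangle$.

The second diagram is the cotangent correspondence of the first. Explicitly, let $Q$ be a chart of $\bCoh_\alpha$, and let $W$ be the smooth variety $Q\times_{\bCoh_\alpha}\widetilde{\bCoh}_\ual$. Consider the natural maps
\[
T^*W\xleftarrow{\ a_d\ }W\times_QT^*Q\xrightarrow{\ a_\pi\ }T^*Q\ .
\]
The pullback of $\bHiggs_\ual$ to $W$ is a closed subscheme of $T^*W$, and its preimage under $a_d$ is the chart of $\widetilde{\bHiggs}_\ual$. For $s=2$ this is \cite[\S3.3.1]{SS}, and the general case follows by composing correspondences. In particular
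\begin{equation}\label{E:liouville}
\pp^*\lambda=\qq^*\lambda\ ,
\end{equation}
since both sides come from $T^*W$. So, for a conic constructible subset $T$ of $\widetilde{\bHiggs}_\ual$, the set $\pp(T)$ is isotropic if and only if $\qq(T)$ is.

Let $\qq^!$ be the smooth pullback along $b$, followed by the refined Gysin pullback $a_d^!$. It raises dimensions by
\[
N=D_\alpha-D_\ual=-\sum_{i<j}(\alpha_i,\alpha_j)\ .
\]
For a Lagrangian $Z'$, the class $\pp_*\qq^![Z']$ has dimension $D_\alpha$ and is supported on the isotropic set $\pp(\qq^{-1}(Z'))$. It is therefore a well-defined Lagrangian cycle.

In Borel--Moore homology, $\pp_*\qq^!$ is the product of \cite{SS}. Indeed, that product is defined through the conormal bundle of $W$ in a product $Q'\times Q$ of charts. Up to the antipodal map, this conormal bundle is the transverse fibre product of $W\times_{Q'}T^*Q'$ and $W\times_QT^*Q$ over $T^*W$.

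We use the functoriality of characteristic cycles \cite[\S9.4]{KS}. With our normalization, it says that $\CC(a_*f)=a_{\pi*}a_d^!\,\CC(f)$, and that $\CC$ commutes with smooth pullback of relative dimension $c$ up to the sign $(-1)^c$. For $b$, this sign is the power of $v=-1$ in the definition of $m$. Hence, as in \cite{He},
\begin{equation}\label{E:CC}
\CC(m(f))=\pp_*\qq^!\,\CC(f)\qquad\text{for all }f\in\bH[\ual]\ .
\end{equation}

For $\nu\in\Q$, put $\bL^{\sst}[\alpha]=\bL(\bHiggs^{\sst}_\alpha)$ and $\bL^{\sst}_\nu=\Z\oplus\bigoplus_{\mu(\alpha)=\nu}\bL^{\sst}[\alpha]$. An extension of two Higgs sheaves of slope $\nu$ is semistable if and only if both of them are. So $\pp_*\qq^!$ makes $\bL^{\sst}_\nu$ a ring, and the cycle class is a homomorphism to the semistable cohomological Hall algebra. By \eqref{E:CC}, the map
\[
\cc\colon\bH[\alpha]\to\bL^{\sst}[\alpha]\ ,\qquad f\mapsto\CC(f)|_{\bHiggs^{\sst}_\alpha}
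\]
is multiplicative on classes of slope $\nu$.

\subsection{Leading terms}
Let $\Wcal\subseteq\bHiggs_\ual$ be a conic open substack whose points satisfy $\Hom(\uF_i,\uF_j)=0$ for $i<j$. For a Lagrangian $Z'$ meeting $\Wcal$, put
\[
Z'_\sharp=\overline{\pp(\qq^{-1}(Z'\cap\Wcal))}\ .
\]

\begin{lemma}\label{L:leading}
\begin{enumerate}
\item[(a)] If the general point of a Lagrangian $Z\subset\bHiggs_\alpha$ lies in $\pp(\qq^{-1}(\Wcal))$, then $Z=Z'_\sharp$ for some Lagrangian $Z'$ meeting $\Wcal$.
\item[(b)] If $\pp$ is generically one-to-one on $\qq^{-1}(Z'\cap\Wcal)$, then $Z'_\sharp$ is a Lagrangian, and $\pp_*\qq^![Z']-[Z'_\sharp]$ is supported on $\pp(\qq^{-1}(Z'\setminus\Wcal))$.
\end{enumerate}
\end{lemma}
\begin{proof}
The stack of extensions of $\uG$ by $\uF$ is the total space of $\mathsf{RHom}(\uG,\uF)[1]$, see \cite{KV}. It is a vector bundle stack wherever $\Ext^2(\uG,\uF)=0$. By Serre duality, $\qq$ is therefore an iterated vector bundle stack over $\Wcal$. So it is smooth there, with irreducible fibres of dimension $N$.

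(a) Choose an irreducible component $T$ of $\pp^{-1}(Z)\cap\qq^{-1}(\Wcal)$ which dominates $Z$. It is conic. By \eqref{E:liouville}, $Z'=\overline{\qq(T)}$ is isotropic. As $\pp$ is representable,
\[
D_\alpha=\dim Z\leq\dim T\leq\dim Z'+N\leq D_\ual+N=D_\alpha\ .
\]
Equality holds throughout. Hence $Z'$ is a Lagrangian and $T=\qq^{-1}(Z'\cap\Wcal)$.

(b) The preimage $\qq^{-1}(Z'\cap\Wcal)$ is reduced and irreducible, of the expected dimension $D_\alpha$. By \cite[Proposition 7.1]{Fu}, the class $\qq^![Z']$ restricts to its fundamental class over $\Wcal$. So $\qq^![Z']$ is the class of its closure plus a class supported on $\qq^{-1}(Z'\setminus\Wcal)$. Now push forward by $\pp$.
\end{proof}

\subsection{Main theorem}
\begin{theorem}\label{T:cc}
Let $\alpha$ have slope $\nu\in\Q$. The map $\cc\colon\bH[\alpha]\to\bL^{\sst}[\alpha]$ is surjective, with kernel $\bI[\alpha]$. The group $\bH^{\iso}_\nu=\Z\oplus\bigoplus_{\mu(\alpha)=\nu}\bH^{\iso}[\alpha]$ is a subring of $\bH_X$, and $\cc$ restricts to an isomorphism of rings
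\[
\bH^{\iso}_\nu\ \stackrel{\sim}{\longrightarrow}\ \bL^{\sst}_\nu\ .
\]
\end{theorem}
\begin{proof}
Put $U=U_\alpha$. By Lemma \ref{L:far}, $\bHiggs^{\sst}_\alpha$ is open in $T^*U$. Every Lagrangian cycle on $T^*U$ is a characteristic cycle, so $\cc$ is surjective. By \eqref{E:CC}, the characteristic cycle of an element of $m(\bH[\beta,\gamma])$ is supported on Higgs sheaves having a Higgs subsheaf of class $\beta$. Hence $\cc(\bI[\alpha])=0$.

For the converse, let $\tp(\uE)$ be the largest class, for $\prec$, of a nonzero Higgs subsheaf of $\uE$. This is the class of the first step of the HN filtration of $\uE$. The function $\tp$ is constructible and takes finitely many values on $T^*U$. We write $\tp(Z)$ for its generic value on a Lagrangian $Z$.

Let $Z$ be a Lagrangian meeting $T^*U$ but not the semistable locus. Put $\beta=\tp(Z)$ and $\gamma=\alpha-\beta$, so that $\mu(\beta)>\nu$. Let $\Wcal\subset\bHiggs_\beta\times\bHiggs_\gamma$ be the open substack of pairs $(\uF,\uG)$ such that $\uF$ is semistable and every nonzero Higgs subsheaf of $\uG$ has slope $<\mu(\beta)$. On $\Wcal$ we have $\Hom(\uF,\uG)=0$. An inclusion $\uF\subset\uE$ lies over $\Wcal$ if and only if $\uF$ is the first HN step of $\uE$; otherwise $\tp(\uE)\succ\beta$. So both parts of Lemma \ref{L:leading} apply, and $Z=Z'_\sharp$ for some $Z'$.

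Choose $h\in\bH[\beta,\gamma]$ with $\CC(h)=[Z']$ over an open substack of finite type containing $b(a^{-1}(U))$. Then $m(h)\in\bI[\alpha]$, and over $U$ we have
\begin{equation}\label{E:tri}
\CC(m(h))=[Z]+\text{a combination of Lagrangians $Z_1$ with }\tp(Z_1)\succ\tp(Z)\ .
\end{equation}

Now suppose that $\cc(f)=0$. Using \eqref{E:tri}, subtract from $f$ an element of $\bI[\alpha]$ which cancels all the components of $\CC(f)|_{T^*U}$ of smallest top. Repeat this step. As $\tp$ takes finitely many values on $T^*U$, we arrive at a function whose characteristic cycle vanishes over $U$. This function vanishes on $U$, so it lies in $\bI[\alpha]$ by Lemma \ref{L:far}. Thus $\ker\cc=\bI[\alpha]$. By Theorem \ref{T:split}, $\cc$ restricts to a bijection $\bH^{\iso}[\alpha]\to\bL^{\sst}[\alpha]$.

It remains to check that $\bH^{\iso}_\nu$ is a subring. Let $f,h\in\bH^{\iso}_\nu$, and let $E=E^+\oplus E^-$ with $E^+\neq0$. Scaling $E^+$ defines a $\C^*$-action on the Quot schemes of $E$, which preserves the integrand of $(fh)(E)$. Only its fixed points contribute to the Euler characteristic. They are the subsheaves $F=F'\oplus F''$ with $F'\subseteq E^+$ and $F''\subseteq E^-$. If such an $F$ contributed, the summands $F'$ of $F$ and $E^+/F'$ of $E/F$ would each be zero or of slope $\nu$. This contradicts $\mu(E^+)>\nu$. So $(fh)(E)=0$.
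\end{proof}

If $r,d$ are coprime, the isoslopy bundles are the indecomposable ones, and $\bHiggs^{\sst}_\alpha$ is a $\C^*$-gerbe over the smooth symplectic variety $M_\alpha$. We obtain the following, which completes the proof of Theorem \ref{T:C}.

\begin{corollary}
For coprime $r,d$, the characteristic cycle identifies the constructible functions on the indecomposable bundles of class $\alpha$ with the conic Lagrangian cycles on $M_\alpha$.
\end{corollary}

\section{Freeness of the algebra of Lagrangian cycles}\label{S:freeL}

In this last section we prove the complex counterpart of Theorem \ref{T:free}. All classes have a fixed slope $\nu\in\Q$. Let $\bHiggs^{\st}_\alpha$ be the stack of stable Higgs bundles. It is a $\C^*$-gerbe over a smooth variety $M^{\st}_\alpha$ of dimension $2n_\alpha$, where $n_\alpha=D_\alpha+1\geq2$. The form $\lambda$ descends to $M^{\st}_\alpha$, and $d\lambda$ is symplectic.

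Put $\bL^{\st}[\ual]=\bL(\prod_i\bHiggs^{\st}_{\alpha_i})$. This group takes the place of a tensor product, since a cycle on a product need not be a sum of products of cycles.

\begin{theorem}\label{T:freeL}
The Hall product $\pp_*\qq^!$ induces an isomorphism
\[
\bigoplus_{s\geq1}\ \bigoplus_{\alpha_1+\dots+\alpha_s=\alpha}\bL^{\st}[\alpha_1,\dots,\alpha_s]\ \stackrel{\sim}{\longrightarrow}\ \bL^{\sst}[\alpha]\ .
\]
\end{theorem}

We need a dimension estimate, adapted from Crawley-Boevey \cite{CB}.

\begin{lemma}\label{L:multfree}
If a Lagrangian $Z$ meets $\bHiggs^{\sst}_\alpha$, then the Jordan--H\"older factors of its general point are pairwise nonisomorphic.
\end{lemma}
\begin{proof}
Let $\uE$ be semistable, and let $\uS_1,\dots,\uS_l$ be its distinct stable factors, of classes $\beta_1,\dots,\beta_l$. Choose a filtration $0=\uE_0\subset\dots\subset\uE_s=\uE$ such that $\uE_t/\uE_{t-1}\simeq\uS_{j(t)}^{\oplus c_t}$ is the full $\uS_{j(t)}$-isotypic part of the socle of $\uE/\uE_{t-1}$, with $c_t>0$. There are finitely many possibilities for the discrete data $(\beta_j,j(t),c_t)$. For one of them, the conic constructible set $T$ of such filtered objects with $\uE\in Z$ dominates $Z$. Thus $\dim T\geq D_\alpha$. Write $n_j=n_{\beta_j}$.

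By \eqref{E:liouville}, $\qq(T)$ is isotropic. The map $(\uS_j)_j\mapsto(\uS_{j(t)}^{\oplus c_t})_t$ pulls back $\lambda$ to a combination, with positive coefficients, of the Liouville forms of the $M^{\st}_{\beta_j}$. The differential of this combination is symplectic. So the tuples $(\uS_j)$ which occur form a subset of $\prod_jM^{\st}_{\beta_j}$ of dimension at most $\sum_jn_j$. Taking automorphisms into account,
\[
\dim\qq(T)\leq\sum_jn_j-\sum_tc_t^2\ .
\]

Let $t'>t$ be the next index with $j(t')=j(t)$, and put $c_{t'}=0$ if there is none. The space $\Hom(\uS_{j(t)},\uE/\uE_t)$ is zero if $t'$ does not exist, and otherwise embeds in $\Hom(\uS_{j(t)},\uE/\uE_{t'-1})$. So its dimension is at most $c_{t'}$. By Serre duality,
\[
\dim\Ext^2(\uE/\uE_t,\uE_t/\uE_{t-1})\leq c_tc_{t'}\ .
\]
The stack of extensions of $\uG$ by $\uF$ has dimension $-(\uG,\uF)+\dim\Ext^2(\uG,\uF)$. Building $\uE$ from its last quotient downwards, we find that the fibres of $\qq$ on $T$ have dimension at most $N+\sum_tc_tc_{t'}$. Here $N=D_\alpha-\sum_tc_t^2(n_{j(t)}-1)$. Altogether,
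\[
0\leq\dim T-D_\alpha\leq\sum_j\Big(\sum_{j(t)=j}c_tc_{t'}-n_j(K_j-1)\Big)\ ,\qquad\text{where }K_j=\sum_{j(t)=j}c_t^2\ .
\]
The inequality $2c_tc_{t'}\leq c_t^2+c_{t'}^2$, summed over consecutive occurrences of $j$, gives $\sum_{j(t)=j}c_tc_{t'}\leq K_j-1$. Since $n_j\geq2$, we conclude that $K_j=1$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:freeL}]
Let $\Wcal\subset\bHiggs_\ual$ consist of the tuples of pairwise nonisomorphic stable Higgs bundles. A partial diagonal of $\prod_iM^{\st}_{\alpha_i}$ is a symplectic subvariety of smaller dimension, so it contains no Lagrangian of the product. Hence the Lagrangians $Z'$ meeting $\Wcal$ form a basis of $\bL^{\st}[\ual]$.

Over $\Wcal$ we have $\dim\Ext^1(\uF_{i+1},\uF_i)=-(\alpha_i,\alpha_{i+1})>0$. As the relevant groups $\Ext^2$ vanish, any choice of classes in these spaces is realized by a filtered object. So at a general point of $\qq^{-1}(Z'\cap\Wcal)$, all consecutive subquotients of length two are nonsplit. Such an object has a unique Jordan--H\"older filtration. Therefore Lemma \ref{L:leading} (b) applies, and $Z'_\sharp$ determines $\ual$ and $Z'$.

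By Lemmas \ref{L:multfree} and \ref{L:leading} (a), every Lagrangian meeting $\bHiggs^{\sst}_\alpha$ has the form $Z'_\sharp$. Thus $Z'\mapsto Z'_\sharp$ is a bijection between the bases of the two sides. The general point of $Z'_\sharp$ has length $s$.

A semistable point of $\pp(\qq^{-1}(Z'\setminus\Wcal))$ either has length greater than $s$ or has a repeated factor. By Lemma \ref{L:multfree}, every semistable component of $\pp_*\qq^![Z']-[Z'_\sharp]$ therefore has generic length greater than $s$. The length is bounded by the rank of $\alpha$, so the map is unitriangular, and hence bijective.
\end{proof}

\end{document}
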